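# The Melnikov Problem for PDE's without Spectral Gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that elliptic tori of any finite dimension persist in infinite dimensional Hamiltonian systems whose normal frequencies obey counting bounds only. No gap, asymptotic expansion or bound on the multiplicities is assumed. If the frequencies grow like $k^\gamma$, $\gamma\ge1/3$, and the perturbation has size $k^{-\xi}$ on the $k$-th mode, then $\xi>1$ suffices. After an arbitrarily small random change of the dispersion law, $\xi>1/2$ suffices for every $\gamma>0$. In particular, on any closed surface, forced nonlinear wave equations with a typical dispersion law have quasi-periodic solutions with any number of frequencies.

## 1. Introduction

This paper is concerned with the persistence of low dimensional elliptic tori when the normal frequencies have no particular structure. The example to keep in mind is the nonlinear wave equation on a compact manifold, where little beyond Weyl's law is known about these frequencies.

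The first results, due to Kuksin [K] and Wayne [W], require simple and well separated frequencies. Double frequencies were treated by Bourgain [B1] and by Chierchia and You [CY]. Bricmont, Kupiainen and Schenkel [BKS] proved an abstract theorem for frequencies of bounded multiplicity which have growing gaps or are asymptotically equidistant.

In higher space dimension, known results rest on the arithmetic of the spectrum. They concern tori [B1, B2, EK, BB1], Lie groups and homogeneous spaces [BCP], spheres, for which Grébert and Paturel [GP] allow clusters of polynomial size, and the disk, for which Dong [D] treats two frequencies. Structure can be traded for strong smoothing by imposing second Melnikov conditions with a loss of derivatives, see [BBHM] and, with exponential smoothing, [LX]. Here we dispense with structure in a range of smoothing where such conditions are not available.

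Let $0<\mu_1\le\mu_2\le\dots$ be listed with multiplicity. We consider
$$H(\phi,I,z)=\omega\cdot I+\tfrac12 I\cdot gI+\tfrac12\sum_k\mu_k|z_k|^2+\lambda U(\phi,I,z),$$
with $(\phi,I)\in\mathbb T^d\times\mathbb R^d$, $z_k\in\mathbb R^2$ and $\lambda$ real. Either $g$ is symmetric and invertible, or $g=0$ and $U$ is independent of $I$ (the *forced case*). Fix weights $c\mu_k^{-1/2}\le\varpi_k\le C\mu_k^C$ and one of the spaces $\ell^1,\ell^2$. Let $X_t$ consist of those $z$ for which $(\mu_k^t\varpi_k|z_k|)_k$ lies in that space, and let $X=X_0$.

Put $D=\omega\cdot\partial_\varphi$, $\mu=\mathrm{diag}(\mu_k)$, $\mathsf J=\bigoplus_k\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\mathbb J(\Phi,J,Z)=(J,-\Phi,\mathsf JZ)$. The curve $(\omega t+\Phi(\omega t),J(\omega t),Z(\omega t))$ is an orbit if $\mathcal T=(\Phi,J,Z)$ solves
$$F(\mathcal T)\equiv\mathbb JD\mathcal T+(0,gJ,\mu Z)+\lambda\nabla U(\varphi+\Phi,J,Z)=0.\tag{1.1}$$

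**(H1) Counting of eigenvalues.** There are $0\le b\le a$ such that, for $t\ge1$,
$$\#\{k:\mu_k\le t\}\le Ct^a,\qquad \#\{k:|\mu_k-t|\le1\}\le Ct^b.$$
One may always take $b=a$.

**(H2) Regularity of the perturbation.** $U$ is real, and is holomorphic and bounded on a complex neighborhood of $\mathbb T^d\times\{0\}\times\{0\}$ in $(\mathbb C/2\pi\mathbb Z)^d\times\mathbb C^d\times X$. On this neighborhood, $\partial_zU$ is holomorphic and bounded with values in $X_\sigma$, for some $\sigma>0$. $U$ may depend on $\omega$, and on the function $v$ introduced below, provided its difference quotients obey the same bounds.

**Theorem 1.1.** *Assume (H1), (H2) and one of the following conditions.*

(i) $2\sigma>\max(a+b,\ 3a-3)$.

(ii) *For some $c_0,\varsigma>0$, one has $\mathrm{dist}(\mu_k-\mu_l,c_0\mathbb Z)\le C\mu_k^{-\varsigma}$ whenever $|\mu_k-\mu_l|\le\mu_k^\varsigma$.*

*Then there is a $\varrho>0$ with the following property. For every bounded open $\Omega\subset\mathbb R^d$ there are sets $\Omega^*_\lambda\subset\Omega$, with $\mathrm{meas}(\Omega\setminus\Omega_\lambda^*)\to0$ as $\lambda\to0$, such that for $\omega\in\Omega^*_\lambda$ equation (1.1) has a real solution whose Fourier coefficients satisfy*
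$$\sum_{q\in\mathbb Z^d}e^{|q|^\varrho}\big(|\Phi(q)|+|J(q)|+\|Z(q)\|_{X_{1+\sigma}}\big)\le|\lambda|^{1/2}.\tag{1.2}$$

Much less smoothing is needed for typical frequencies. Let $\psi\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $c_{ij}$ be independent and uniform on $[0,1]$, and set
$$v(t)=\delta_0\sum_{i,j\ge0}\frac{4^{-i}c_{ij}}{\log(2+j)}\,\psi(2^it-j).\tag{1.3}$$
Here $\delta_0>0$ is any number small enough that $0\le v\le1$ and $|v'|\le1/2$. Denote the law of $v$ by $\mathbb P$.

**Theorem 1.2.** *Assume (H1), (H2) and $2\sigma>b$, and replace $\mu_k$ by $\mu_k+v(\mu_k)$ in (1.1). Then a solution satisfying (1.2) exists for all $(\omega,v)$, $\omega\in\Omega$, outside a set whose $\mathrm{meas}\times\mathbb P$ measure tends to $0$ as $\lambda\to0$.*

The modification is small in $C^1$, vanishes at infinity and preserves all multiplicities.

Let us compare these statements with [BKS], when $\mu_k\asymp k^\gamma$. There the normal variables are $(x,\dot x)$, and $\partial_xU$ maps the $\ell^1$ space of weight $k^s$ to that of weight $k^{s+\xi-\gamma}$. In the variables $z=(\mu^{1/2}x,\mu^{-1/2}\dot x)$ this is (H2) with $\varpi_k=k^s\mu_k^{-1/2}$ and $\sigma=\xi/\gamma$, while $a=1/\gamma$.

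The gap hypotheses of [BKS] imply (ii), which is close to the setting of [GP]. What is new is (i) and Theorem 1.2, which assume no gaps at all:

| | given frequencies | typical frequencies |
|---|---|---|
| growth $\mu_k\asymp k^\gamma$ only | $\xi>1$, $\gamma\ge1/3$ | $\xi>1/2$, $\gamma>0$ |
| bounded local density ($b=0$) | $\xi>1/2$ | $\xi>0$ |

The first row corresponds to trace class and Hilbert–Schmidt perturbations. By contrast, at frequency $t$ there are up to $t^{a+b}$ second Melnikov conditions, each removing measure $t^{-\sigma}$, so imposing them all calls for $\sigma>a+b$.

Our solutions are Gevrey in the angles rather than analytic, and we claim neither uniqueness nor analyticity in $\lambda$. We do not know whether the thresholds are optimal.

The proof combines a Newton scheme with a multiscale analysis in the manner of Bourgain [B2] and Berti and Bolle [BB1, BB2]. The new ingredient is a bound on the length of resonant chains. We follow the resolvent of a small box through finitely many resolutions and show that, on average, the exchange between two sites is governed by the Hilbert–Schmidt norm of the coupling. Under (i), this forces chains to be straight, so that they climb in energy until they meet a region of low spectral density.

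Collinearity of chains also appears in [D], where it comes from the asymptotics of Bessel zeros. Hilbert–Schmidt spectral averaging is familiar for random operators [AENSS]. Expansions like (1.3) were used by Chulaevsky [C] to produce independence.

Section 2 gives the application to PDE's. Sections 3 and 4 describe the scheme and the spaces. The inductive bounds are stated in Section 5 and proved in Section 6. Section 7 contains the main measure estimate, and Section 8 completes the proofs. A technical lemma is proved in the appendix.

## 2. Wave and Plate Equations on Compact Manifolds

Let $\mathcal M$ be any closed Riemannian manifold of dimension $\nu\ge2$. For $r\ge1$, let $P=(1-\Delta)^{r/2}$ and $P_v=P+v(P)$. We consider
$$\partial_t^2u+P_v^2u=\lambda f(\omega t,x,u),\qquad\omega\in\mathbb R^d.\tag{2.1}$$
We assume that $f$ is real and that, for some $s>\nu/2$, the map $(\phi,u)\mapsto f(\phi,\cdot,u)\in H^s(\mathcal M)$ is holomorphic near $\mathbb T^d\times\{0\}$.

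**Theorem 2.1.** *Let $d\ge1$ be arbitrary. Equation (2.1) has a small solution $u=\mathcal U(\omega t,x)$, with $\mathcal U:\mathbb T^d\to H^{s+2r}$ of Gevrey class,*

(a) *for $v=0$ and a set of $\omega$ of asymptotically full measure as $\lambda\to0$, if $r>\nu-\frac12$;*

(b) *for a set of $(\omega,v)$ of asymptotically full measure, if $r>\frac12(\nu-1)$.*

Part (b) covers the wave equation ($r=1$) on every closed surface, and the plate equation ($r=2$) in dimension $\nu\le4$. The wave equation with $v=0$ is not covered.

**Proof.** Expand $z=(P_v^{1/2}u,P_v^{-1/2}\partial_tu)$ in eigenfunctions of $P$, and use $\ell^2$ with $\varpi_k=\mu_k^{s/r-1/2}$. We are in the forced case, with $\partial_zU=(-P_v^{-1/2}f,0)$. Since $H^s$ is an algebra, (H2) holds with $\sigma=1$.

By [H], the number of eigenvalues of $\sqrt{-\Delta}$ below $t$ is $c\,t^\nu+O(t^{\nu-1})$. Hence (H1) holds with $a=\nu/r$ and $b=(\nu-1)/r$. Condition (i) reads $r>\max(\nu-\frac12,\frac35\nu)=\nu-\frac12$, and $2\sigma>b$ reads $2r>\nu-1$. ∎

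## 3. The Newton Scheme

The derivative of (1.1) is $F'=\mathbb JD+S(\varphi)$, with $S$ symmetric. As in [BB2], a moving frame makes it almost triangular. Write $\partial=\partial_\varphi$, $\Xi=1+\partial\Phi$, $\mathcal C=-\Xi^{-T}(\partial Z)^T\mathsf J$, and define the columns
$$M_1=(\Xi,\partial J,\partial Z),\qquad M_2=(0,\Xi^{-T},0),\qquad M_3=(0,\mathcal C,1).$$
Let $M=(M_1,M_2,M_3)$ and $S_{ij}=M_i^TSM_j$. One has $M_1^T\mathbb JM_2=1$ and $M_1^T\mathbb JM_3=0$.

Differentiating (1.1) in $\varphi$ gives $F'M_1=\partial F$. Therefore
$$F'(M_1y_1)=(\partial F)y_1+\mathbb JM_1Dy_1,\qquad M_1^TF'u=D(M_1^T\mathbb Ju)+(\partial F)^Tu.$$
For $y=(y_1,y_2,y_3)$ these identities yield
$$M^TF'My=\big(Dy_2,\ -Dy_1+S_{22}y_2+S_{23}y_3,\ Ly_3+S_{32}y_2\big)+\mathcal Ry.\tag{3.1}$$
Here, with $\mathcal I=M_1^T\mathbb JM_1$,
$$\mathcal Ry=M^T(\partial F)y_1+\big(\mathcal IDy_1+(\partial F)^T(M_2y_2+M_3y_3),\,0,\,0\big),$$
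$$L=\mathsf JD+\mu+V,\qquad V=\lambda U_{zz}+\lambda(\mathcal C^TU_{Iz}+U_{zI}\mathcal C)+\mathcal C^T(g+\lambda U_{II})\mathcal C.\tag{3.2}$$

Let $\langle\cdot\rangle$ denote the mean over $\mathbb T^d$. The second identity above, applied to $u=M_1$, and integration by parts give
$$D\mathcal I=M_1^T\partial F-(\partial F)^TM_1,\qquad\langle\mathcal I\rangle=0,\qquad\langle M_1^TF\rangle=0.\tag{3.3}$$
Thus $\mathcal R$ is of the size of $F$, and the problem is to invert $L$.

## 4. Spaces

It suffices to take $\Omega=\{C_0^{-1}\le|\omega|\le C_0\}$, with $C_0\ge2$. The parameter $\pi$ is $\omega$ in Theorem 1.1. In Theorem 1.2 it is $(\omega,v)$, with the supremum distance on $v$, and $\mu$ in $F$ and $L$ stands for $\mu+v(\mu)$. In both cases the parameter space is compact, and "meas" denotes its natural measure.

For a function $f$ on $\mathbb T^d$ depending on $\pi$, let $\|f\|_\alpha$ be the supremum plus the Lipschitz constant of $\pi\mapsto f$ in the norm $\sum_qe^{\alpha|q|^\varrho}\|f(q)\|$. We use $1\le\alpha\le2$. The function $Z$ is measured in $X_{1+\sigma}$, the last component of $F$ in $X_\sigma$, and $V$ in $\mathcal L(X,X_\sigma)$. The pairings in Section 3 are bounded because $\varpi_k\ge c\mu_k^{-1/2}$.

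These are algebra norms. By Taylor expansion and Cauchy estimates, $\nabla U(\varphi+\Phi,J,Z)$ and $\nabla^2U(\varphi+\Phi,J,Z)$ are analytic in $\mathcal T$ on a small ball, uniformly in $\alpha$. We impose
$$|\omega\cdot q|\ge n_0^{-1}|q|^{-d},\qquad q\ne0,\tag{4.1}$$
where $n_0$ is large. This removes measure $O(1/n_0)$. The operators $\partial$ and, on functions of mean zero, $D^{-1}$ then map $\|\cdot\|_\alpha$ to $\|\cdot\|_{\alpha-\delta}$ with norm at most $Cn_0^2\delta^{-C}$.

The norm of a finite real symmetric matrix on $\ell^2$ is its spectral radius, which is bounded by any operator norm. Apply this to finite sections of the real and imaginary parts of $\mu^{\sigma/2}V(q)\mu^{\sigma/2}$, acting on $X_{\sigma/2}$. We get, for real symmetric $V$,
$$\sum_qe^{\alpha|q|^\varrho}\|\mu^{\sigma/2}V(q)\mu^{\sigma/2}\|_{\ell^2\to\ell^2}\le C\|V\|_\alpha,\tag{4.2}$$
and likewise for difference quotients.

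Let $\Sigma=i\mathsf J$, a hermitian involution commuting with $\mu$. In Fourier space, $L$ is the case $\theta=0$ of the self-adjoint operator
$$L(\theta)(q,q')=\big(\mu+(\theta+\omega\cdot q)\Sigma\big)\delta_{qq'}+V(q-q').$$
We call $\theta+\omega\cdot q$ the *energy* of the site $q$. Translating by $q$ replaces $\theta$ by this energy. Let $B_r$ be the lattice ball $|q|\le r$, and let $G_r(\theta)$ be the inverse of the restriction of $L(\theta)$ to $B_r$. Its norms are Hilbert space norms unless stated otherwise.

We shall use the following theorem [JLS]. A Lipschitz map from a subset of an $m$-dimensional normed space into a Banach space extends to the whole space, with its Lipschitz constant multiplied by at most $Cm$. In measure estimates, it allows us to regard $V$ as defined for all values of the finitely many parameters being varied.

## 5. Inductive Bounds

Fix $0<\kappa<1/10$. In case (i), take it so small that
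$$\tfrac32(a-1)_++10\kappa<\sigma(1-3\kappa).\tag{5.1}$$
Set
$$\varrho=\kappa/5,\quad\varrho_1=(1-\kappa/5)\varrho,\quad\varrho_2=(1-\kappa/10)\varrho,\quad C_1=d+a+2,\quad\chi=2C_1/\kappa.$$
At step $n$ we use $N=N_n=2^n$, $\alpha_n=1+1/n$, $\delta_n=(\alpha_n-\alpha_{n+1})/20$, and
$$\varepsilon_n=e^{-N^{\varrho_2}},\quad A=A_n=e^{(\log N)^2},\quad\zeta=e^{-(\log N)^3},\quad R=(\log N)^{4/\varrho}.$$
We write $x\lesssim y$ for $x\le C(\log N)^Cy$. The constants $c,C$ do not depend on $n$ or $n_0$, and $n\ge n_0$ is always large.

Let $\Omega_{n_0}$ be defined by (4.1), and put $V_m=0$ for $m<n_0$. Suppose that for $n_0\le m\le n$ we have decreasing closed sets $\Omega_m$ and real symmetric $V_m$ on $\Omega_m$, with
$$\|V_m-V_{m-1}\|_{\alpha_m}\le\varepsilon_{m-1}^{1/2}.\tag{5.2}$$
In particular, $\|V_n\|_{\alpha_n}$ is small. From now on $L$ and $G_r$ refer to $V=V_n$.

**Proposition 5.1.** *Assume that (a) below holds at the earlier steps. Then there is a closed $\Omega_{n+1}\subset\Omega_n$, with $\mathrm{meas}(\Omega_n\setminus\Omega_{n+1})\le N^{-c}$, on which the following is true.*

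(a) *For $|\theta|\le N$ outside $N^{C_1}$ intervals of length $4/A_n$, one has $\|G_N(\theta)\|\le A_n$, and $\|G_N(\theta)(0,p)\|\le e^{-N^{\varrho_1}}$ for $|p|\ge N/2$.*

(b) *There is a real linear operator $\mathcal G_n$, from $X_\sigma$-valued to $X_{1+\sigma}$-valued functions, such that for $\alpha_{n+1}+2\delta_n\le\alpha\le\alpha_n$,*
$$\|\mathcal G_nf\|_{\alpha-\delta_n}\le e^{3N^{\varrho_1}}\|f\|_\alpha,\qquad\|L\mathcal G_nf-f\|_{\alpha-2\delta_n}\le\varepsilon_n^2\|f\|_\alpha .$$

For large steps $m<n_0$ the operator is diagonal, and (a) follows from (H1).

An energy $\theta$ is called *$r$-regular* if $\|G_r(\theta)\|\le A$ and $\|G_r(\theta)(0,p)\|\le\zeta$ for $|p|\ge r/2$. A *chain* is a finite sequence of sites with steps of length at most $5R$. The following estimate, proved in Section 7, is the only place where (i), (ii) or the randomness of $v$ is used.

**Proposition 5.2.** *For $\pi\in\Omega_n$ outside a relatively open set of measure at most $N^{-c}$, the following holds for every $\theta$. If the energies of a chain are not $R$-regular and have modulus in $(N^{1/\chi},2C_0N)$, then its diameter is at most $N^{1-2\kappa}$.*

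## 6. Proof of Proposition 5.1

### 6.1. Eigenvalue Variation

Fix $v$ and write $(\theta,\omega)=t(\bar\theta,\bar\omega)$, with $|\bar\omega|=1$ and $|\theta|\le2N$. Then
$$t^{-1}L(\theta)=(\bar\theta+\bar\omega\cdot q)\Sigma+t^{-1}(\mu+V(t\bar\omega)).$$
Since $\mu\ge\mu_1>0$ and $V$ is small in Lipschitz norm, the eigenvalues of this operator on $B_N$ decrease in $t$ at rate at least $c$. By (H1) and min-max, only $CN^{d+a}$ of them can approach zero. So $\|G_N\|>A/2$ for a set of $t$ of measure at most $CN^{d+a}/A$.

By Fubini and Chebyshev, after removing a parameter set of measure $C/N$ we have
$$\|G_N(0)\|\le A,\qquad \mathrm{meas}\{|\theta|<2N:\|G_N(\theta)\|>A/2\}\le N^{C_1}/A.$$
As $L$ is 1-Lipschitz in $\theta$, the last set contains the $1/A$-neighborhood of $\{|\theta|\le N:\|G_N(\theta)\|>A\}$. The latter is therefore covered by $N^{C_1}$ intervals of length $4/A$.

We define $\Omega_{n+1}$ by these conditions and by Proposition 5.2.

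### 6.2. Irregular Sites

Let $m=\lceil n/\chi\rceil$ and $\ell=N_m$. Given $|\theta|\le N$, call a site *regular* if its energy is $R$-regular or $\ell$-regular.

By (5.2), $\|V_n-V_m\|\le C\varepsilon_m^{1/2}$. Hence (a) at step $m$ and the resolvent identity show that all energies in $[-\ell,\ell]$ are $\ell$-regular, apart from $\ell^{C_1}$ intervals of length $4/A_m$. By (4.1), each such interval contains the energy of at most one site of $B_N$.

A self-avoiding chain of irregular sites in $B_N$ thus has at most $\ell^{C_1}$ sites of energy in $[-\ell,\ell]$. Proposition 5.2 applies to the pieces between them. Consequently, *every chain of irregular sites in $B_N$ has diameter at most*
$$(\ell^{C_1}+1)(N^{1-2\kappa}+10R)\le N^{1-\kappa}.\tag{6.1}$$

### 6.3. Decay of the Green's Function

**Lemma 6.1.** *Let $|\theta|\le N$ and $\|G_N(\theta)\|\le A$. Let $\mathcal E\supset\mathbb Z^d\setminus B_N$, $1\le\alpha\le\alpha_n-\delta_n$, and $w=\alpha\,\mathrm{dist}(\cdot,\mathcal E)^\varrho$. Then $G_N(\theta)$ is bounded by $e^{N^{\varrho_1}}$ in the norm $\|u\|_w=\max_qe^{w(q)}\|u(q)\|$.*

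**Proof.** Let $u=G_Nf$ with $\|f\|_w=1$, and let $\mathsf m=\|u\|_w$ be attained at $q$. If $\mathrm{dist}(q,\mathcal E)\le N^{1-\kappa/4}$, the bound follows from $\|u(q)\|\le N^CA$.

Otherwise, $w$ varies by at most $1$ on the ball of radius $N^{1-\kappa/2}$ around $q$, because $\varrho<\kappa/4$. Let $u'$ be the restriction of $e^{w(q)}u$ to this ball. A discarded value at distance $t$ from $q$ is at most $\mathsf me^{\alpha t^\varrho}$, and for such $t$,
$$\alpha_n(t-3N^{1-\kappa})^\varrho-\alpha t^\varrho\ge(\log N)^3 .$$
Therefore
$$\|u'(p)\|\le3\mathsf m\ \text{ for all }p,\qquad\|(Lu')(p)\|\le3+\zeta\mathsf m\ \text{ for }|p-q|\le3N^{1-\kappa}.$$

Let $p$ be a regular site with $|p-q|\le2N^{1-\kappa}$. Solve for $u'(p)$ in the ball of radius $r\in\{R,\ell\}$ around $p$. A contribution from outside this ball contains a step of length at least $r/2$, either in $G_r$ or in $V$, and so carries a factor $\zeta$. This gives
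$$\|u'(p)\|\le N^CA(1+\zeta\mathsf m).\tag{6.2}$$

Let $\mathcal K$ consist of $q$ and of the sites reached from $q$ by a chain whose other sites are irregular. By (6.1), $\mathcal K$ lies within $N^{1-\kappa}+5R$ of $q$. All sites at distance in $(0,5R]$ from $\mathcal K$ are regular. If $1_{\mathcal W}$ is the indicator of the $2R$-neighborhood of $\mathcal K$, then
$$L1_{\mathcal W}u'=1_{\mathcal W}Lu'+[V,1_{\mathcal W}]u'.$$
In the commutator, steps of length at most $R$ involve only sites to which (6.2) applies. Longer steps have total weight at most $\zeta$. Applying $G_N$, we find $\mathsf m=\|u'(q)\|\le N^CA^2(1+\zeta\mathsf m)$, whence $\mathsf m\le2N^CA^2$. ∎

Taking $\mathcal E=\{|p|\ge N/2\}$ and using Section 6.1 proves (a).

### 6.4. The Approximate Inverse

Take $\theta=0$ and $w=(\alpha-\delta_n)\,\mathrm{dist}(\cdot,\{0\}\cup B_N^c)^\varrho$. This weight is at most $(\alpha-\delta_n)|q|^\varrho$, with equality on $B'=B_{N/2}$.

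We first transfer Lemma 6.1 to the spaces $X_t$. Let $K$ be $2C_0N$ times the projection on the modes $\mu_k\le2C_0N$. The diagonal part of $L+K$ on $B_N$ is at least $\mu/2$. By a Neumann series, its inverse $G'$ is bounded for $\|\cdot\|_w$, both on $\ell^2$ and from $X_\sigma$ to $X_{1+\sigma}$. Now
$$G_N=G'+G'(K+KG_NK)G',$$
and on the range of $K$ the three norms agree up to a factor $N^C$. So $G_N:X_\sigma\to X_{1+\sigma}$ is bounded by $N^Ce^{N^{\varrho_1}}$ for $\|\cdot\|_w$. By the resolvent identity, its Lipschitz constant in $\pi$ is at most $N^Ce^{2N^{\varrho_1}}$.

Put $u=G_N1_{B_N}f$ and $\mathcal G_nf=1_{B'}u$. The first bound in (b) follows. Moreover,
$$L\mathcal G_nf-f=-1_{B'^c}f+1_{B'^c}V1_{B'}u-1_{B'}V1_{B_N\setminus B'}u .$$
Each term is either evaluated at $|q|\ge N/4$ or contains a step of $V$ of length at least $N/4$. Giving up a further $\delta_n$ gains a factor $e^{-\delta_n(N/4)^\varrho}$, which proves the second bound. ∎

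## 7. Measure Estimate

In this section we prove Proposition 5.2. *Irregular* now means not $R$-regular. Since $\overline{L(\theta)(q,q')}=L(-\theta)(-q,-q')$, it suffices to consider positive energies. The exceptional set is relatively open because irregularity is an open condition.

Choose $\kappa_1>0$ so that $100\chi\kappa_1$ is smaller than $\kappa$ and $\sigma$. We also require it to be smaller than $2\sigma-a-b$ in case (i), and smaller than $2\sigma-b$ in Theorem 1.2. Set
$$1/\tau=\lceil N^{\kappa_1}\rceil,\qquad\eta_l=\tau^l,\qquad l_*=\lceil(2a+\sigma+3)/\kappa_1\rceil,\qquad R_*=R^{d+11}.$$
Note that $l_*$ does not depend on $N$.

### 7.1. Levels

Let $B$ be a translate of $B_R$. Consider the restriction $L_B(x)$ as a function of parameters $x$, with Lipschitz constant $\lesssim1$ for the supremum norm of $x$. We assume that (4.2) and its Lipschitz version hold with right side $\lesssim1$.

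Suppose that the energies of the sites of $B$ lie in $[\Theta/2,2\Theta]$, where $\Theta\ge N^{1/\chi}/2$, and put $\epsilon=\Theta^{-\sigma}$. For each $q\in B$, let $\Pi_q$ project on a fixed set of modes with $\Sigma=-1$ and $\mu_k\in[\Theta/2,2\Theta]$. Let $\mathcal D=L_B-V$. We assume that:

- on the range of $\Pi_q$, $\mathcal D$ is a constant matrix minus an affine scalar function $s_q(x)$;
- on the range of $1-\Pi_q$, one has $|\mathcal D|\gtrsim1$.

We use the algebra norms $\|T\|_{(m)}=\max_q\sum_{q'}e^{m|q-q'|^\varrho}\|T(q,q')\|$. Up to a factor $\lesssim1$, $\|\cdot\|_{(0)}$ is the operator norm.

Off the range of $\Pi=\bigoplus\Pi_q$ we have $\|\mu^{-\sigma}\mathcal D^{-1}\|\lesssim\Theta^{-\sigma}+\Theta^{-1}$. By (4.2), a Neumann series inverts that part of $L_B$, with $\|\cdot\|_{(1)}\lesssim1$. The Schur complement on the range of $\Pi$ is a hermitian matrix
$$H(x)=H_0-\mathrm{diag}(s_q(x))+W(x),$$
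where $H_0$ is constant and block diagonal. Since $W$ begins and ends with a factor $\Pi\mu^{-\sigma/2}$, both $W$ and its Lipschitz constant are $\lesssim\epsilon$ in $\|\cdot\|_{(1)}$. Moreover,
$$\|H^{-1}\|\le\|L_B^{-1}\|,\qquad\|L_B^{-1}\|_{(m)}\lesssim1+\|H^{-1}\|_{(m)}\quad(0\le m\le1).\tag{7.1}$$
Let $\mathsf n$ be the size of $H$, and let $\mathsf d=\|L_B^{-1}\|^{-1}$. By (7.1), if $\mathsf d\le N^{-c}$ then $H$ has an eigenvalue of modulus $\lesssim\mathsf d$.

Divide the parameter space into the nested grids of cubes of side $\eta_l$. Let $x_l$ be the lower corner of the $l$-th cube containing $x$, and set
$$\Gamma_l=\eta_l\big(H(x_l)-i\eta_l\big)^{-1}.$$
The *level* of $x$ is the least $l\le l_*$ such that $\|\Gamma_l(q,q')\|>\tau^4$ for some $q\ne q'$. Such a pair is called *strong*. The level is $\infty$ if there is no such $l$.

Given $\mathfrak l$, which is either $\{0\}$ or a line through the origin, put
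$$Y_l=\tau^{-2}\mathsf n\epsilon^2+\sum_{q-q'\notin\mathfrak l}\|\Gamma_l(q,q')\|_{HS}^2 .$$
The following lemma is proved in the appendix.

**Lemma 7.1.** (a) *If $x$ has level $l<\infty$, then $\eta_l\le\tau^{-5}\epsilon$ and $\mathsf d(x)\le\tau^{-5}\eta_l$. If $x$ has level $\infty$ and $\mathsf d(x)\ge\eta_{l_*}$, then the energy of the center of $B$ is regular.*

(b) *One has $Y_0\lesssim\tau^{-2}\mathsf n\epsilon^2$. On a cube of side $\eta_l$ where the level exceeds $l$, with $l<l_*$,*
$$Y_{l+1}\lesssim Y_l+\tau^2\sum_{q-q'\notin\mathfrak l}\|K_q\Gamma_l(q,q')K_{q'}\|_{HS}^2,\tag{7.2}$$
*where the matrix $K_q$ depends on the subcube only through $s_q(x_{l+1})$. For any set of values of $s_q(x_{l+1})$ with mutual distances $\gtrsim\eta_{l+1}$, the sum over this set obeys*
$$\sum\big(\|K_qu\|^2+\|K_q^*u\|^2\big)\lesssim\tau^{-2}\|u\|^2.\tag{7.3}$$

### 7.2. Double Resonances and Case (ii)

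Fix $v$. For an integer $j\in[N^{1/\chi}/2,\,3C_0N]$, apply Section 7.1 with
$$B=B_R,\quad\Theta=j,\quad x=(\theta,\omega),\quad|\theta-j|\le R_*^2/2,\quad s_q=\theta+\omega\cdot q,$$
and with $\Pi_q$ selecting the frequencies within $R_*^2$ of $j$. Write $H_j,\mathsf n_j,\epsilon_j$ for the resulting objects. By (H1),
$$\mathsf n_j\lesssim j^b,\qquad\sum_{j\le t}\mathsf n_j\lesssim t^a.$$
The level of an energy $\theta$ is defined using $j=\lfloor\theta\rfloor$. From now on, $h$ denotes a lattice vector with $R^5\le|h|\le R_*$. There are $\lesssim1$ of them.

**Lemma 7.2.** *Let $\delta\le N^{-c}$. The set of $\omega$ such that $\mathsf d(\theta)\le\delta$ and $\mathsf d(\theta+\omega\cdot h)\le\delta$ for some $\theta\in[j,j+1)$ has measure $\lesssim\mathsf n_j^2\delta$.*

**Proof.** Each ordered eigenvalue of $H_j$ decreases in $\theta$ at a rate in $[\frac12,2]$, and is $2R$-Lipschitz in $\omega$. Fix the indices of the two small eigenvalues. Suppose both are $\le\delta'$ in modulus at $(\theta,\omega)$ and at $(\theta',\omega+th/|h|)$, where $\delta'\lesssim\delta$. Then both $|\theta'-\theta|$ and $\big|\theta'-\theta+t|h|\big|$ are at most $C(\delta'+R|t|)$. Since $|h|\ge R^5$, we get $|t|\le C\delta'$. Now use Fubini and sum over the indices. ∎

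We apply this with $\delta=\eta_{l_*}$ for all $j$ and $h$. After removing measure $\lesssim N^{2a+1}\eta_{l_*}\le N^{-1}$, we have:

**(E1)** *Two sites differing by some $h$ never both have $\mathsf d\le\eta_{l_*}$.*

Now assume (ii). By Lemma 7.1(a), an irregular energy $\theta$ has $\mathsf d\le N^{-c}$. Since $W$ is small, $|\mu_k-\theta-\omega\cdot p|\le N^{-c'}$ for some $k$ and some $p\in B_R$. If $\theta+\omega\cdot h$ is irregular too, then (ii) gives
$$\mathrm{dist}(\omega\cdot h',c_0\mathbb Z)\le N^{-c''}\quad\text{for some }0<|h'|\le2R_*.$$
This happens for a set of measure $\lesssim N^{-c''}$. Outside it, irregular chains have diameter at most $2R^5$, which proves Proposition 5.2 in case (ii).

### 7.3. Case (i): Exclusion of Corners

Fix $j$ and $h$. Call a nonzero $e\in B_{2R}$ *transverse* if $\mathrm{dist}(h,\mathbb Re)>R^2$. Nonparallel vectors of $B_{2R}$ make an angle at least $cR^{-2}$, and $|h|\ge R^5$. Hence the nonzero vectors of $B_{2R}$ which are not transverse are exactly those lying in some $\mathfrak l$. Define $Y_l$ with this $\mathfrak l$.

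For $x_l=(\theta_l,\omega_l)$, set
$$\Psi_l=\sum_E\frac{\eta_l^2}{E^2+\eta_l^2},$$
where $E$ runs over the eigenvalues of $H_j(\theta_l+\omega_l\cdot h,\omega_l)$.

**Lemma 7.3.** *On a cube of side $\eta_l$ where the level exceeds $l<l_*$, the mean of $Y_{l+1}\Psi_{l+1}$ is $\lesssim\tau Y_l\Psi_l$. For any $\mathfrak l$, the mean of $Y_{l+1}$ is $\lesssim Y_l$.*

**Proof.** The mean is taken over $\tau^{-d-1}$ corners, which lie in $\eta_{l+1}\mathbb Z^{d+1}$. Consider an arithmetic progression of corners along which every ordered eigenvalue $E$ decreases by at least $\eta_{l+1}/2$ per step. We claim that, along it,
$$\sum\Psi_{l+1}\lesssim\Psi_l.\tag{7.4}$$
Indeed, on the cube each $E$ varies by at most $k\eta_l$, for some $1\le k\lesssim1$. If $|E|\le2k\eta_l$ at $x_l$, then $E$ contributes at most $C$ to the left side and $\gtrsim1$ to the right side. Otherwise it contributes at most $\tau^{-1}\cdot4\eta_{l+1}^2/E^2$ to the left and at least $\eta_l^2/2E^2$ to the right.

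Using progressions in the $\theta$ direction, we see that the mean of $\Psi_{l+1}$ is $\lesssim\tau\Psi_l$. This handles the first term of (7.2).

Next, fix a pair $q\ne q'$. The values of $(s_q,s_{q'})$ lie in $(\eta_{l+1}\mathbb Z)^2$. By (7.3), applied to columns and then to rows, the sum over these values satisfies
$$\tau^2\sum\|K_q\Gamma_l(q,q')K_{q'}\|_{HS}^2\lesssim\tau^{-2}\|\Gamma_l(q,q')\|_{HS}^2.\tag{7.5}$$
Each fiber of $(s_q,s_{q'})$ contains at most $\tau^{-d+1}$ corners. This proves the second assertion.

If $e=q-q'$ is transverse, let $e'=|e|^2h-(e\cdot h)e\in\mathbb Z^d$. The step $\eta_{l+1}(-e'\cdot q,\,e')$ preserves $s_q$ and $s_{q'}$. It increases the energy of every site $h+p$, $p\in B_R$, by
$$\eta_{l+1}\,e'\cdot(h+p-q)\ge\eta_{l+1}|e'|(R^2-2R),$$
and it changes $W$ by $\lesssim\epsilon\eta_{l+1}$. So (7.4) holds along progressions with this step.

Each fiber is covered by $\lesssim\tau^{-d+2}$ such progressions. Indeed, once prolonged by $1/\tau$ steps they are disjoint, and stay in a cube of side $\lesssim\eta_l$. Combining this with (7.5), the pair contributes to the mean
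$$\lesssim\tau^{d+1}\tau^{-2}\tau^{-d+2}\,\|\Gamma_l(q,q')\|_{HS}^2\Psi_l=\tau\|\Gamma_l(q,q')\|_{HS}^2\Psi_l.\qquad∎$$

Iterate the lemma over $\theta\in[j,j+1)$ and the unit cubes meeting $\Omega$. Since $\Psi_0\le\mathsf n_j$, we obtain
$$\int_{\text{level}\,\ge l}Y_l\Psi_l\,dx\lesssim\eta_l\tau^{-2}\mathsf n_j^2\epsilon_j^2,\qquad\int_{\text{level}\,\ge l}Y_l\,dx\lesssim\tau^{-2}\mathsf n_j\epsilon_j^2.\tag{7.6}$$

Suppose $\theta$ has level $l$, with a strong transverse pair, and that $\mathsf d(\theta+\omega\cdot h)\le\tau^{-5}\eta_l$. Then $Y_l\ge\tau^8$ and $\Psi_l\gtrsim\tau^{10}$ on the whole cube. Projecting such cubes to the $\omega$ variables costs a factor $\eta_l^{-1}$. By (7.6), the corresponding $\omega$ have measure $\lesssim\tau^{-20}\mathsf n_j^2\epsilon_j^2$.

The sum over $j$, $h$ and $l$ is $\lesssim\tau^{-20}N^{-(2\sigma-a-b)/\chi}\le N^{-c}$. After removing these frequencies, we have:

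**(E2)** *If $\theta$ has level $l$ with a strong pair $q,q'$, and $\mathsf d(\theta+\omega\cdot h)\le\tau^{-5}\eta_l$, then $h$ lies within $R^2$ of the line $\mathbb R(q-q')$.*

### 7.4. Case (i): Walls

Put
$$\bar{\mathsf n}=N^{(a-1)_++4\kappa},\qquad\bar\epsilon=N^{-\sigma(1-3\kappa)},\qquad\bar\eta=\bar\epsilon\,\bar{\mathsf n}^{-1/2}\ge\eta_{l_*}.$$
Cover $[N^{1-3\kappa},2C_0N]$ by consecutive intervals of length $N^{1-3\kappa}$. By (H1) and the pigeonhole principle, each contains a subinterval of length $10R_*^2$ with $\lesssim N^{a-1+3\kappa}$ frequencies. We call its central part of length $R_*^2$ a *wall*. For $\theta$ in a wall and $j=\lfloor\theta\rfloor$, we have $\mathsf n_j\le\bar{\mathsf n}$ and $\epsilon_j\le\bar\epsilon$.

We remove two further sets of $\omega$.

- The first consists of those for which some energy in a wall has a level $l$ with $\eta_l\ge\bar\eta$. By the second bound in (7.6), with $\mathfrak l=\{0\}$, it has measure $\lesssim\tau^{-10}\bar{\mathsf n}\bar\epsilon^2/\bar\eta$ per wall.
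- The second is given by Lemma 7.2, with $\delta=\tau^{-5}\bar\eta$ and $\theta$ in a wall. It has measure $\lesssim\tau^{-5}\bar{\mathsf n}^2\bar\eta$ per wall.

The total is $\lesssim N^{3\kappa}\tau^{-10}\bar{\mathsf n}^{3/2}\bar\epsilon\le N^{-c}$, by (5.1). By Lemma 7.1(a), we now have:

**(E3)** *Two sites differing by some $h$, with energies in the same wall, are never both irregular.*

Suppose that the endpoints of an irregular chain are more than $N^{1-2\kappa}$ apart. Put $R_1=R^{d+10}$. Let $p_0$ be the first site, and let $p_{i+1}$ be the site following the last visit of the chain to the ball of radius $R_1$ around $p_i$. This defines at least $N^{1-2\kappa}/3R_1$ points, with
$$R_1<|p_{i+1}-p_i|\le R_1+5R,\qquad|p_{i+2}-p_i|>R_1 .$$

Among three consecutive points, take one of least level. By (E1) and Lemma 7.1(a), this level $l$ is finite, and the other two points have $\mathsf d\le\tau^{-5}\eta_l$. By (E2), all three lie within $R^2$ of a line whose direction is some nonzero $e\in B_{2R}$.

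In view of the distances, $p_{i+1}-p_i$ and $p_{i+2}-p_{i+1}$ both equal $\pm R_1e/|e|+O(R^2)$, with the same sign. By (4.1), $R_1|\omega\cdot e|/|e|\ge R^7$. Hence the energies of the $p_i$ are monotone, with increments of modulus between $1$ and $2C_0R_1$.

These energies sweep a range longer than $3N^{1-3\kappa}$, and so they cross a wall. Two consecutive $p_i$ then have energies in that wall, contradicting (E3). This proves Proposition 5.2 in case (i).

### 7.5. Typical Frequencies

We now assume the hypotheses of Theorem 1.2. Let $m$ be a large integer, independent of $N$. An irregular chain of diameter greater than $2R^6$ contains $m+1$ sites which lie within $R^6$ of its first site and are at mutual distances at least $R^5$. By (E1), at least $m$ of them have $\mathsf d\ge\eta_{l_*}$.

Translate the first site to the origin. There are $\lesssim1$ choices for the $m$ sites. Fix one choice, and let $B^1,\dots,B^m$ be the disjoint balls of radius $R$ around them. Fix also $\omega$ satisfying (4.1).

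Choose $i$ with $2^{-i}\asymp R^{-7(d+1)}$, and put $\delta=\delta_04^{-i}$. By (4.1), the energies of distinct sites in these balls differ by much more than $2^{-i}$. Write $\theta=\Theta+\delta x_0$, with $\Theta\in\delta\mathbb Z$ and $x_0\in[0,1)$. There are $\lesssim N$ relevant values of $\Theta$, and we fix one.

Condition on the coefficients $c_{i'j}$ with $i'\ne i$. Let $\beta(t)$ be $t+v(t)$ with the terms of scale $i$ omitted. Then $\frac12\le\beta'\le\frac32$, and the omitted terms are $O(\delta)$. For each site $q$ of the balls, let $j_q$ be an integer nearest to $2^i\beta^{-1}(\Theta+\omega\cdot q)$. These integers differ from one another by at least $10$.

Put $x_q=c_{ij_q}$, and condition on all remaining coefficients. Let $\Pi_q$ select the modes with $|2^i\mu_k-j_q|\le1$, where $\mu_k$ is the unmodified frequency. The assumptions of Section 7.1 then hold for each ball, with $x=(x_0,(x_q)_q)$ in a unit cube of dimension $\lesssim1$:

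- Off the range of $\Pi_q$, we have $|\mathcal D|\ge2^{-i-2}-C\delta\gtrsim1$.
- On the range of $\Pi_q$, the $q$-th bump equals $1$ and the bumps of the other sites vanish. So $s_q=\delta x_0-\delta x_q/\log(2+j_q)$.
- The extension of $V$ in the variables $x_q$ costs a factor $\lesssim1$, by Section 4.

Also $\mathsf n\lesssim\Theta^b$ for each ball.

For the ball $B^k$, let $\bar Y^k_l$ be $Y_l$, with $\mathfrak l=\{0\}$, stopped at the level of that ball. Fix a cube of side $\eta_l$ and the coordinate $x_0$ of its subcubes. The matrices $K_q$ in (7.2) then depend on distinct coordinates $x_q$, and so are independent. By (7.3), the mean of $\|K_qu\|^2+\|K_q^*u\|^2$ is $\lesssim\tau^{-1}\|u\|^2$.

It follows that the mean of $\prod_k\bar Y^k_{l+1}$ over the cube is $\lesssim\prod_k\bar Y^k_l$. Hence
$$\int\prod_{k=1}^m\bar Y^k_{l_*}\,dx\lesssim\big(\tau^{-2}\Theta^{b-2\sigma}\big)^m .$$

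If all $m$ sites are irregular and have $\mathsf d\ge\eta_{l_*}$, then all $m$ levels are finite, by Lemma 7.1(a). The integrand is then at least $\tau^{8m}$ on a cube of side $\eta_{l_*}$. Projecting out $x_0$ and summing over $\Theta$ and over the choices of sites, we find that the probability of a long chain is
$$\lesssim N\eta_{l_*}^{-1}\big(\tau^{-10}N^{-(2\sigma-b)/\chi}\big)^m .$$
For $m$ large this is at most $N^{-1}$. Integrating over $\omega$ completes the proof of Proposition 5.2. ∎

## 8. Proof of Theorems 1.1 and 1.2

Let $n_0$ be the largest integer with $C|\lambda|\le\varepsilon_{n_0}$, and put $\mathcal T_{n_0}=0$. We construct real $\mathcal T_n$ on $\Omega_n$ such that
$$\|F(\mathcal T_n)\|_{\alpha_n}\le\varepsilon_n,\qquad\|\mathcal T_n-\mathcal T_{n-1}\|_{\alpha_n}+\|\partial(\mathcal T_n-\mathcal T_{n-1})\|_{\alpha_n}\le\varepsilon_{n-1}^{3/4}.\tag{8.1}$$
The first bound holds for $n=n_0$. Given (8.1) up to $n$, the operators $V_m$ defined by (3.2) satisfy (5.2). Proposition 5.1 provides $\Omega_{n+1}$ and $\mathcal G_n$. Note that $\mathcal A=e^{3N^{\varrho_1}}=\varepsilon_n^{-o(1)}$.

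Suppose first that $g$ is invertible. We check that
$$T_n=\langle S_{22}\rangle-t_n,\qquad t_n=\langle S_{32}^T\mathcal G_nS_{32}\rangle,$$
is close to $g$. Clearly $\langle S_{22}\rangle=g+o(1)$ and $t_{n_0}=O(\mathcal A\lambda^2)$.

The functions $h_n=\mathcal G_nS_{32}$ are bounded by $\mathcal A$, and solve $Lh_n=S_{32}$ up to $\varepsilon_n^2$. From step $n-1$ to step $n$, both $V$ and $S_{32}$ change by $O(\varepsilon_{n-1}^{3/4})$. Since $L$ is symmetric, it follows that, up to errors $O(\mathcal A^2\varepsilon_{n-1}^{3/4})$,
$$t_n\approx\langle(Lh_{n-1})^Th_n\rangle=\langle h_{n-1}^TLh_n\rangle\approx t_{n-1}^T .$$
These errors are summable. So $T_n=g+o(1)$ uniformly in $n$, and $T_n^{-1}$ has Lipschitz norm at most $C\mathcal A$.

Write $M^TF=(f_1,f_2,f_3)$. By (3.3), $\langle f_1\rangle=0$. Define
$$y_2=\bar y-D^{-1}f_1,\qquad y_3=-\mathcal G_n(f_3+S_{32}y_2),\qquad y_1=D^{-1}(f_2+S_{22}y_2+S_{23}y_3).$$
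The constant $\bar y$ is chosen so that the last bracket has mean zero. This is a linear equation with matrix $T_n$. In the forced case $f_2$, $S_{22}$ and $S_{23}$ vanish, and we take $\bar y=0$, $y_1=0$, so that $\Phi$ stays zero.

Put $\mathcal T_{n+1}=\mathcal T_n+My$. Each application of $\partial$, $D^{-1}$ or $\mathcal G_n$ reduces $\alpha$ by at most $2\delta_n$. Hence $My$ and $\partial(My)$ are bounded by $\mathcal A^C\varepsilon_n\le\varepsilon_n^{3/4}$ in $\|\cdot\|_{\alpha_{n+1}}$.

By (3.1), $M^T(F+F'My)$ is the sum of $\mathcal Ry$ and of the error made by $\mathcal G_n$. Both are $O(\mathcal A^C\varepsilon_n^2)$, by (3.3) and Proposition 5.1(b). The matrix $M^T$ is block triangular with bounded inverse, and the Taylor remainder is quadratic in $My$. Therefore
$$\|F(\mathcal T_{n+1})\|_{\alpha_{n+1}}\le\mathcal A^C\varepsilon_n^2\le\varepsilon_{n+1},$$
because $2^{\varrho_2}<2$. This proves (8.1) for $n+1$.

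On $\Omega^*_\lambda=\bigcap_n\Omega_n$, the sequence $\mathcal T_n$ converges with its derivatives to a solution of (1.1). Its norm is at most $2\varepsilon_{n_0}^{3/4}\le|\lambda|^{1/2}$, by the maximality of $n_0$. The measure removed is at most
$$C/n_0+\sum_{n\ge n_0}N_n^{-c},$$
which tends to zero with $\lambda$. ∎

## Appendix

**Proof of Lemma 7.1.** Since $H-W$ is block diagonal, the off-diagonal blocks of $\Gamma_l$ are $\lesssim\epsilon/\eta_l$. This gives the bound on $\eta_l$ in (a) and the bound on $Y_0$ in (b).

If a pair is strong, then $\|\Gamma_l\|>\tau^4$. So $H(x_l)$ has an eigenvalue of modulus below $\tau^{-4}\eta_l$. As $H(x)-H(x_l)$ is $\lesssim\eta_l$, (7.1) gives $\mathsf d(x)\le\tau^{-5}\eta_l$.

*One step.* Suppose the level exceeds $l$. Write $\eta=\eta_l$ and $\Gamma=\Gamma_l=\Gamma^{\rm d}+O$, where $\Gamma^{\rm d}$ is block diagonal and $\|O\|_{(0)}\lesssim\tau^4$. Then
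$$H(x_{l+1})-i\eta_{l+1}=H(x_l)-i\eta+\eta(T+T_1).$$
Here $T_1=(W(x_{l+1})-W(x_l))/\eta$ satisfies $\|T_1\|_{(1)}\lesssim\epsilon$. The matrix $T$ acts at the site $q$ as the scalar
$$t_q=i(1-\tau)-\big(s_q(x_{l+1})-s_q(x_l)\big)/\eta,\qquad|t_q|\lesssim1 .$$

From $\mathrm{Im}\,\Gamma=\Gamma^*\Gamma>0$ we infer that $\Gamma_{qq}$ is invertible, with $\mathrm{Im}\,\Gamma_{qq}^{-1}\le-1$. Hence $\mathcal B_q=\Gamma_{qq}^{-1}+t_q$ satisfies $\mathrm{Im}\,\mathcal B_q\le-\tau$. Define
$$K_q=(1+t_q\Gamma_{qq})^{-1}=1-t_q\mathcal B_q^{-1},\qquad\|K_q\|\lesssim\tau^{-1}.$$

If $\mathrm{Im}\,\mathcal B\le-\tau$, then $\|e^{-it\mathcal B}\|\le e^{-\tau t}$ for $t\ge0$. Plancherel's theorem gives
$$\int_{\mathbb R}\|(\mathcal B-s)^{-1}u\|^2ds\le\pi\tau^{-1}\|u\|^2 .$$
By the resolvent identity, the integrand varies by a bounded factor on intervals of length $\tau$. The same holds for $\mathcal B^*$. This proves (7.3).

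Let $K=\bigoplus K_q$, which commutes with $T$. Expanding in $O$ gives
$$\hat\Gamma\equiv(1+\Gamma T)^{-1}\Gamma=K\Gamma^{\rm d}+\sum_{k\ge0}(-KOT)^kKOK,\qquad\Gamma_{l+1}=\tau(1+\hat\Gamma T_1)^{-1}\hat\Gamma.\tag{A.1}$$
Since $\|\hat\Gamma\|\le1/\tau$, we have $\|\Gamma_{l+1}-\tau\hat\Gamma\|_{HS}^2\lesssim\tau^{-2}\mathsf n\epsilon^2\le Y_l$.

The matrices supported on $q-q'\in\mathfrak l$ form an algebra containing $K$ and $T$. Let $O^\perp$ be the part of $O$ outside it. The part outside this algebra of the $k$-th term in (A.1) is a sum of $k+1$ products, each containing a factor $O^\perp$. The terms with $k\ge1$ thus contribute $\lesssim\tau\|O^\perp\|_{HS}$ in total. The term $k=0$ gives the sum in (7.2). This proves (b).

*Decay.* Suppose the level is $\infty$, and put $m_l=2^{-l}$. We show by induction that $\|\Gamma_l\|_{(m_l)}\lesssim1$. For $l=0$ this follows from a Neumann series in $W$. If it holds for $l$, the Cauchy–Schwarz inequality gives
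$$\|O\|_{(m_{l+1})}\le\|O\|_{(m_l)}^{1/2}\|O\|_{(0)}^{1/2}\lesssim\tau^2.\tag{A.2}$$
Both expansions in (A.1) then converge in $\|\cdot\|_{(m_{l+1})}$, and they give the bound for $l+1$.

Finally, let $l=l_*$ and $\mathsf d(x)\ge\eta=\eta_{l_*}$. Write $H(x)=H(x_l)-i\eta+\eta T'$, where $T'$ is diagonal up to $\lesssim\epsilon$ in $\|\cdot\|_{(1)}$. Then
$$\eta H(x)^{-1}=(1+\Gamma T')^{-1}\Gamma,\qquad\|(1+\Gamma T')^{-1}\|=\|1-\eta H(x)^{-1}T'\|\lesssim1 .$$
By (A.2), $1+\Gamma T'$ differs from a block diagonal matrix by $\lesssim\tau^2$ in $\|\cdot\|_{(m_{l+1})}$. That block diagonal matrix therefore has an inverse of norm $\lesssim1$. A Neumann series and (7.1) yield
$$\|L_B^{-1}\|_{(m_{l_*+1})}\lesssim\eta_{l_*}^{-1}\le N^C .$$
Since $l_*$ is fixed and $R^\varrho=(\log N)^4$, the energy of the center is $R$-regular. ∎

## References

[AENSS] Aizenman, M., A. Elgart, S. Naboko, J. Schenker and G. Stolz: Moment analysis for localization in random Schrödinger operators. Invent. Math. **163**, 343–413 (2006).

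[BBHM] Baldi, P., M. Berti, E. Haus and R. Montalto: Time quasi-periodic gravity water waves in finite depth. Invent. Math. **214**, 739–911 (2018).

[BB1] Berti, M. and P. Bolle: Sobolev quasi-periodic solutions of multidimensional wave equations with a multiplicative potential. Nonlinearity **25**, 2579–2613 (2012).

[BB2] Berti, M. and P. Bolle: A Nash–Moser approach to KAM theory. Fields Inst. Commun. **75**, 255–284 (2015).

[BCP] Berti, M., L. Corsi and M. Procesi: An abstract Nash–Moser theorem and quasi-periodic solutions for NLW and NLS on compact Lie groups and homogeneous manifolds. Comm. Math. Phys. **334**, 1413–1454 (2015).

[B1] Bourgain, J.: Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schrödinger equations. Annals of Math. **148**, 363–439 (1998).

[B2] Bourgain, J.: *Green's Function Estimates for Lattice Schrödinger Operators and Applications*. Princeton University Press (2005).

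[BKS] Bricmont, J., A. Kupiainen and A. Schenkel: Renormalization group and the Melnikov problem for PDE's. arXiv:math-ph/0102036 (2001).

[CY] Chierchia, L. and J. You: KAM tori for 1D nonlinear wave equations with periodic boundary conditions. Comm. Math. Phys. **211**, 497–525 (2000).

[C] Chulaevsky, V.: Anderson localization for generic deterministic operators. J. Funct. Anal. **262**, 1230–1250 (2012).

[D] Dong, Y.: Quasi-periodic response solutions for the cubic Klein–Gordon equation on the disk. arXiv:2612.34163 (2026).

[EK] Eliasson, L. H. and S. Kuksin: KAM for the nonlinear Schrödinger equation. Annals of Math. **172**, 371–435 (2010).

[GP] Grébert, B. and E. Paturel: KAM for the Klein Gordon equation on $\mathbb S^d$. arXiv:1601.00610 (2016).

[H] Hörmander, L.: The spectral function of an elliptic operator. Acta Math. **121**, 193–218 (1968).

[JLS] Johnson, W. B., J. Lindenstrauss and G. Schechtman: Extensions of Lipschitz maps into Banach spaces. Israel J. Math. **54**, 129–138 (1986).

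[K] Kuksin, S. B.: Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum. Funkts. Anal. Prilozh. **21**, 22–37 (1987).

[LX] Li, Y. and L. Xu: KAM for Hamiltonian partial differential equations with weaker spectral asymptotics. arXiv:1202.5847 (2012).

[W] Wayne, C. E.: Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory. Comm. Math. Phys. **127**, 479–528 (1990).
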